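# Scaling limits of the East kinetically constrained model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The East model is the simplest kinetically constrained model whose time scales diverge faster than any power of $1/q$, where $q$ is the density of infected sites. In 2002 Aldous and Diaconis raised the problem of finding the limit, as $q\to0$, of the stationary process viewed on the length scale $1/q$. We solve this problem. The limit is not unique: the rescaled process converges along a sequence $q\to0$ if and only if
$$\log_2\Big(\frac1q\log_2\frac1q\Big)\quad\text{converges modulo }1.$$
The limits form a circle of distinct reversible Markov processes on Poisson configurations, and we give their Dirichlet forms explicitly. The same criterion governs the convergence in law of the normalised infection time of the origin.

## 1 Introduction

Kinetically constrained models (KCM) are spin systems with a product equilibrium measure, in which a site may be updated only if enough nearby sites are infected. They were devised to describe liquids close to the glass transition, so the regime of interest is that of a vanishing density $q$ of infections (see [10]).

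Most of the rigorous equilibrium theory in this regime concerns the *size* of time scales. A landmark is the theorem of Hartarsky, Martinelli and Toninelli [9] that the infection time $\tau_0$ of the origin in the two-dimensional FA-2f model is $\exp((\pi^2/9+o(1))/q)$. Such results leave open what is actually observed on this time scale. Does $\tau_0/\mathbb E[\tau_0]$ have a limit law? Does the whole process have a scaling limit?

These questions were made precise by Aldous and Diaconis [1] for the East model, whose relaxation mechanism also drives several universality classes of KCM [10]. The description of its stationary dynamics is singled out as an open problem in [5]. In this paper we determine all its scaling limits.

### 1.1 East model background

The East model [11] on $\mathbb Z$ is constructed as follows. Each site carries a rate one Poisson clock. If the clock at $x$ rings while $x-1$ is infected, we say that $x$ is *hit*. An independent coin then makes $x$ infected with probability $q$ and healthy with probability $p=1-q$. The *half-line process* is defined in the same way on $\{1,2,\dots\}$, with site $0$ permanently infected. Both are reversible w.r.t. the product measure $\mu$ with infection density $q$.

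We write $\mathbb P_\mu$ for the law of the stationary process on $\mathbb Z$ and $\tau_0$ for the first time the origin is infected. We denote by $T_{\rm rel}$ and $T_{\rm rel}(L)$ the relaxation times on $\mathbb Z$ and on $[1,L]$. Throughout the paper
$$N=\log_2(1/q),\qquad T=\mathbb E_\mu[\tau_0].$$

In order to act at distance $L$, an isolated infection has to create about $\log_2L$ others [6, 16]. It was proved in [1, 4] that $\log_2T_{\rm rel}\sim N^2/2$. Chleboun, Faggionato and Martinelli [5] then determined $T_{\rm rel}(L)$ for $L=O(1/q)$ up to a factor $q^{O(1)}$. We will use two other results of theirs [5, Theorems 1 and 4]:
$$T_{\rm rel}(L)\le4T_{\rm hit}(L),\qquad T_{\rm rel}(d/q)\asymp T_{\rm rel}(d'/q)\quad\text{for fixed }d,d'>0.\tag{1.1}$$
Here $T_{\rm hit}(L)$ is the mean time for the half-line process to heal $L$, when $L$ is the only infection apart from $0$.

A limiting description of the dynamics is known after a quench, on length scales which stay bounded as $q\to0$ [8]. On the equilibrium scale $1/q$ a diverging number of scales interact, and no such description was available.

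### 1.2 The continuum East processes and main result

Let $X^q(t)$ be the set of infected sites of the stationary half-line process at time $tT$, multiplied by $q$. Define $\bar X^q(t)$ in the same way from the process on $\mathbb Z$. Convergence of point processes evolving in time always means convergence of finite-dimensional distributions for the vague topology. The *phase* of $q$ is
$$\varphi(q)=N+\log_2N\pmod 1.$$

We now describe the limits. For $r\ge0$, $x>0$ and $\varphi\in\mathbb R/\mathbb Z$ set
$$\alpha_r=(2/\pi)^r\,2^{r(r+1)/2},\qquad G_r(x)=\alpha_re^{-2^rx},\qquad G^\varphi(x)=\max_{r\in\varphi+\mathbb Z,\ r\ge0}G_r(x).$$
Fix $R>0$ and let $\Pi$ be the law of a unit intensity Poisson process $X$ on $(0,R]$. The *gap* $a=a(X,y)$ of $y\in X$ is the distance from $y$ to the preceding point of $X\cup\{0\}$. For $f\in L^2(\Pi)$ let $\nabla_yf(X)=f(X)-f(X\setminus\{y\})$, and define a measure on $(0,R]$ by
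$$\nu_f(J)=\Pi\Big(\sum_{y\in X}\mathbf 1_{\{a\in J\}}\,G^\varphi(a)\,(\nabla_yf)^2\Big).$$
Thus $\nu_f(J)$ is the Dirichlet form of a process in which points with gap $a\in J$ are born and die at rate $G^\varphi(a)$. Finally, let
$$\mathcal E^\varphi(f)=\lim_{\ell\to0}\frac{\nu_f([\ell,R])}{\log_2(1/\ell)},\qquad \mathrm{Dom}=\Big\{f\in L^2(\Pi):\sup_{\ell>0}\nu_f([\ell,2\ell])<\infty\Big\}.\tag{1.2}$$

**Theorem 1.1.** *The following hold for every $\varphi\in\mathbb R/\mathbb Z$.*

*(a) For every $R$ the limit (1.2) exists on $\mathrm{Dom}$ and defines a Dirichlet form on $L^2(\Pi)$. The associated stationary Markov processes are consistent in $R$, so they define a process $X^\varphi$ on $(0,\infty)$. Seen from a uniform point of $(0,R]$, it converges as $R\to\infty$ to a translation invariant process $\bar X^\varphi$ on $\mathbb R$.*

*(b) Let $\Theta^\varphi(t)$ be the covariance of the numbers of points of $\bar X^\varphi(0)$ and $\bar X^\varphi(t)$ in $(0,1]$. Then $c_\varphi=\int_0^\infty\Theta^\varphi\in(0,\infty)$. If $q\to0$ and $\varphi(q)\to\varphi$, then*
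$$X^q\to X^\varphi(c_\varphi\,\cdot),\qquad \bar X^q\to\bar X^\varphi(c_\varphi\,\cdot),\qquad\mathbb P_\mu(\tau_0>tT)\to\Theta^\varphi(c_\varphi t).$$

*(c) As $\rho\to\infty$,*
$$1-\Theta^\varphi(1/\alpha_\rho)\sim\log2\cdot\rho\,2^{-\rho}\max_{v\in\varphi-\rho+\mathbb Z}v2^{-v}.\tag{1.3}$$
*In particular, distinct phases give distinct limits in (b), even up to a linear change of time.*

**Corollary 1.2.** *Along a sequence $q\to0$, each of $X^q$, $\bar X^q$ and $\tau_0/T$ converges if and only if $\varphi(q)$ does. No choice of time scale makes $\tau_0$ converge in law, as $q\to0$, to a limit in $(0,\infty)$.*

**Remark 1.3.** The last factor in (1.3) oscillates between $1/2$ and $1/(e\log2)\approx0.53$, so the dependence on the phase should be hard to see in simulations.

### 1.3 Comparison with earlier predictions

Two descriptions of the stationary dynamics had been proposed. The superdomain picture of Sollich and Evans [16] rests on a separation of time scales which was ruled out in [5]. Aldous and Diaconis [1, Section 2.4] predicted a single limit, in which each point emits waves that instantly resample an interval to its right. For recent approximate theories see [17].

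Theorem 1.1 confirms that the limiting dynamics is Markovian on Poisson configurations. It differs from the prediction of [1] in two respects. The limit depends on the phase, and it has no waves (Remark 6.1). The theorem also shows that the correlation functions at different low temperatures do not collapse exactly onto one curve. We make no claim about regularity of paths, and the analogous questions for FA-2f remain open.

### 1.4 Behind Theorem 1.1: high-level ideas

Let $\kappa(L)$ be the rate at which an isolated infection manages to hit the site at distance $L$. The classical mechanism [1, 16] is to place an infection at some $a\approx L/2$, which must then hit $L$ before being hit itself. This suggests that
$$\kappa(L)\approx q\sum_aH\big(\kappa(a),\kappa(L-a)\big),\qquad H(u,v)=\frac{uv}{u+v}.\tag{1.4}$$
There are two problems to solve.

(1) *Determine $\kappa$ on the scale $1/q$.* We prove (1.4) with small errors in Section 2. Its continuum version maps $G_{r+1}$ exactly to $G_r$, so it preserves $r$ modulo $1$. In Appendix A we follow the recursion from the lattice scale and find that it selects $r\in\varphi(q)+\mathbb Z$. Related oscillations occur in de Bruijn's analysis of binary partitions [3]. A Liouville-type argument then turns bounds up to constants into asymptotics (Section 3).

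(2) *Show that $\kappa$ determines the whole dynamics.* A macroscopic change requires a cascade of infections at all smaller scales, and each dyadic scale records the same cost. This is why (1.2) is an energy per scale, in the spirit of [2, 12]. For the lower bound on the limiting form (Section 4) we transfer energy to finer scales by inserting midpoints, and show that only a finite amount is ever counted twice. For the upper bound (Section 5) we prove an exact inequality which dominates the East semigroup by a single-site dynamics.

## 2 Hitting rates

### 2.1 Notation

We identify a configuration with its set of infections. The letters $c,C$ denote positive constants which may change from line to line. The *history* of a set of sites consists of their initial states, clocks and coins. We constantly use two consequences of the orientation of the constraint.

- Given the history to the left of $x$ and the clock at $x$, the state of $x$ at a given time is its initial one if $x$ has not been hit. Otherwise $x$ is infected with probability $q$.
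- Given the history up to $x$, the sites to the right of $x$ perform an East process with a prescribed time-dependent boundary condition.

Let $\theta_x$ be the first time $x$ is hit and $\sigma_\ell$ the first time $[1,\ell]$ is healthy. Let $\mathbb P_S$ be the law of the half-line process started from $S$. An *excursion* of $[1,\ell]$ is a maximal time interval during which $[1,\ell]$ is not healthy. Excursions start at rate $q$, so their intensity measure is $\mathbf n=q\mathbb P_{\{1\}}$. Kac's formula gives $\mathbf n(\sigma_\ell)=p^{-\ell}-1$. We set
$$\kappa(1)=1,\qquad\kappa(L)=\mathbf n(\theta_L<\sigma_{L-1})\quad(L\ge2).$$

Finally, let $h_t(L)$ be the supremum of the probability of $\theta_L\le t$, starting from $\varnothing$, over all deterministic piecewise constant trajectories of site $0$. Both $\kappa$ and $h_t$ are non-increasing, and
$$h_t(L+L')\le h_t(L)h_t(L').\tag{2.1}$$

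### 2.2 Hitting probabilities

**Lemma 2.1.** *Write $\kappa=\kappa(L)$.*

*(i) $h_t(L)\le\min\big(\kappa t,\ p^{-L}(1-e^{-\kappa t})\big)$.*

*(ii) Starting from $\mu$, for any trajectory of site $0$, the event $\theta_L>t$ has probability at least $p^Le^{-\kappa t}$.*

*(iii) For $\delta\in(0,1)$ we have $\mathbb P_\varnothing(\theta_L\le t)\ge1-e^{-(1-\delta)\kappa t}-qL/\delta$.*

*Proof.* The case $L=1$ is trivial. Consider the process on $[1,L-1]$ killed at $\theta_L$. Let $-\mathsf H_s$ be its generator at time $s$ and $-\mathsf H$ its generator when $0$ is infected. The function $u(S)=\mathbb P_S(\sigma_{L-1}<\theta_L)\in(0,1]$ satisfies $\mathsf Hu=\kappa\mathbf 1_\varnothing$. Hence $\mu(u\mathsf H_su)\le\mu(u\mathsf Hu)=\mu(\varnothing)\kappa$.

We tilt the process as in [7]: remove the killing and multiply the rate of each jump $S\to S'$ by $u(S')/u(S)$. The measure $u^2\mu/\mu(u^2)$ is invariant for the tilted process, whatever the boundary does. On survival, the original law has density
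$$\frac{u(S_0)}{u(S_t)}\exp\Big(-\int_0^t\frac{\mathsf H_su}{u}(S_s)\,ds\Big)$$
w.r.t. the tilted one. By Jensen's inequality, the survival probability starting from $u^2\mu/\mu(u^2)$ is at least $e^{-w\kappa t}$, where $w=\mu(\varnothing)/\mu(u^2)\in[p^L,1]$. This gives (ii). Since $w$ is the initial weight of $\varnothing$, it also gives $wh_t(L)\le1-e^{-w\kappa t}$, whence (i).

For (iii), the time spent in $\varnothing$ before $\theta_L$ is exponential with rate $\kappa$. The time spent outside $\varnothing$ during $[0,t]$ has mean at most $qLt$, and we apply Markov's inequality. ∎

The next lemma improves (i) when $t$ is too short for the midpoint to be hit.

**Lemma 2.2.** *If $1\le b<L/2$ and $\kappa(b)t\le1/2$, then $h_t(L)\le2qL\big(\kappa(L-b)t+(\kappa(b)t)^2\big)$.*

*Proof.* Let $s_1<s_2<\dots$ be the ends of the excursions of $[1,b]$ during which $b+1$ is hit. By Lemma 2.1(i) and the strong Markov property, $s_i\le t$ has probability at most $(\kappa(b)t)^i$. If $\theta_L\le t$, one of the following occurs.

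- The interval $(b,L)$ is healthy at every $s_i\le\theta_L$. Then $L$ is hit during an excursion of $[1,b]$ at whose beginning $(b,L)$ was healthy. These excursions occupy a mean time at most $qbt$ in $[0,t]$. Conditioning on the history of $[1,b]$, this case has probability at most $qb\,\kappa(L-b)t$.
- The interval $(L-b,L)$ contains an infection at some $s_i\le t$. This requires $\theta_{L-b}\le s_i\le t$, and the mean number of such $i$ is at most $2\kappa(L-b)t$. Conditioning on the history of $[1,L-b]$, this case has probability at most $2qb\,\kappa(L-b)t$.
- At some $s_i\le\theta_L$ the interval $(b,L-b]$ contains an infection and $(L-b,L)$ is healthy. This has probability at most $\sum_i(\kappa(b)t)^i\cdot qL\cdot\kappa(b)t$. ∎

### 2.3 The recursion

**Proposition 2.3.** *For $1\le b<L\le1/q$,*
$$\kappa(L)\le q\sum_{b<a<L}H\big(\kappa(a),\kappa(L-a)\big)+CqL\,\kappa(L-b)+C(qL)^2\kappa(b+1).$$

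*Proof.* By Lemma 2.1(i), $\mathbf n(\theta_L<\sigma_b)\le\kappa(L-b)\mathbf n(\sigma_b)\le CqL\kappa(L-b)$.

If instead $\sigma_b<\theta_L<\sigma_{L-1}$, let $a\in(b,L)$ be the leftmost infection at time $\sigma_b$, so that $\sigma_b=\sigma_{a-1}$. The $\mathbf n$-measure of the event that $a$ is infected at time $\sigma_{a-1}$ is $q\kappa(a)$. Given this event, $(a,L)$ contains an infection at that time with probability at most $qL$. It therefore suffices to prove that
$$\mathbb P_{\{a\}}(\theta_L<\sigma_{L-1})\le\frac{\kappa'}{\kappa+\kappa'}+CqL,\qquad\kappa=\kappa(a),\quad\kappa'=\kappa(L-a).\tag{2.2}$$

Let $\zeta$ be the end of the first excursion of $[1,a-1]$ during which $a$ is hit. At time $\zeta$ the interval $[1,L-1]$ is healthy with probability at least $1-qL$. Conditioning on the history of $[1,a]$ and using Lemma 2.1(i), the l.h.s. of (2.2) is at most $qL+p^{-L}(1-\psi)$, where $\psi=\mathbb E[e^{-\kappa'\zeta}]$.

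Let $\delta=\mathbf n(\sigma_{a-1})\le CqL$. Decomposing according to the first excursion and using $e^{-x}\ge1-x$, we get
$$(q+\kappa')\psi\ge\kappa-\kappa'\delta+(q-\kappa-\kappa'\delta)\psi.$$
Thus $\psi\ge\kappa/(\kappa+\kappa')-2\delta$, which proves (2.2). ∎

For the converse we use an electrical network. Its vertices are the subsets $S$ of $[1,L-1]$ and a cemetery $\dagger$. If $x\notin S$ and $x-1\in S\cup\{0\}$, we join $S$ to $S\cup\{x\}$ with conductance $q(q/p)^{|S|}$. If $L-1\in S\cup\{0\}$, we join $S$ to $\dagger$ with conductance $(q/p)^{|S|}$. Then $\kappa(L)$ is the effective conductance between $\varnothing$ and $\dagger$. Let $\underline\kappa(L)$ be the same quantity after deleting all non-empty $S$ with $\min S>0.55L$.

An excursion visits a deleted vertex only if $(b,L)$ contains an infection at time $\sigma_b$, where $b=\lfloor0.55L\rfloor$. Hence
$$\kappa(L)-qL\,\kappa(\lceil0.55L\rceil)\le\underline\kappa(L)\le\kappa(L).\tag{2.3}$$

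**Proposition 2.4.** *For $L\ge2$,*
$$\underline\kappa(L)\ge(1+\sqrt{qL})^{-2}\,q\sum_{L/3\le a\le0.55L}H\big(\underline\kappa(a),\underline\kappa(L-a)\big).$$

*Proof.* Let $\psi_a$ be the unit current flow for $\underline\kappa(a)$, which has energy $\varrho_a=1/\underline\kappa(a)$. For each $a$ in the sum we build a unit flow from $\varnothing$ to $\dagger$ in three parts.

1. Follow $\psi_a$, omitting its edges to $\dagger$.
2. Replace each omitted edge by the infection of $a$. Then follow part 1 backwards with $a$ infected, ending in $\{a\}$.
3. Follow $\psi_{L-a}$ translated by $a$, with $a$ infected.

Their energies are at most $\varrho_a$, $\varrho_a/q$ and $\varrho_{L-a}/q$. Label each edge by the larger set $S$ among its endpoints. In part 2 we have $\max S=a$ and $\min S\le0.55^2L<L/3$, while in part 3 we have $\min S=a\ge L/3$. So all the parts 2 and 3 have disjoint supports. (For $L\le3$ only $a=1$ occurs, and this is checked directly.)

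Average these flows with probability weights $w_a$. By Thomson's principle and the triangle and Cauchy–Schwarz inequalities,
$$\sqrt{\varrho_L}\le\sum_aw_a\sqrt{\varrho_a}+\Big(\frac1q\sum_aw_a^2(\varrho_a+\varrho_{L-a})\Big)^{1/2}\le(1+\sqrt{qL})\Big(\frac1q\sum_aw_a^2(\varrho_a+\varrho_{L-a})\Big)^{1/2}.$$
It remains to take $w_a$ proportional to $1/(\varrho_a+\varrho_{L-a})$. ∎

## 3 The hitting rate on the equilibrium scale

### 3.1 Bounds up to constants

The following consequence of Propositions 2.3 and 2.4 is purely analytic. Its proof is deferred to Appendix A.

**Proposition 3.1.** *There exist $T_*=T_*(q)$ and absolute constants $x_0,C$ such that, for each $x\in(0,x_0]$ and all $q$ small enough depending on $x$,*
$$C^{-1}G^{\varphi(q)}(x)\le T_*\,\kappa(\lceil x/q\rceil)\le CG^{\varphi(q)}(x),\qquad T_*\,\kappa(\lfloor1/q\rfloor)\ge C^{-1}.$$

Let $n_x(t)$ be the indicator that $x$ is infected at time $t$. Orientation and reversibility give
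$$\mathrm{Cov}_\mu(n_x(0),n_y(t))=\mathbf 1_{\{x=y\}}\,pq\,\mathbb P_\mu(\theta_0>t),\qquad p\,\mathbb P_\mu(\theta_0>t)\le\mathbb P_\mu(\tau_0>t)\le\mathbb P_\mu(\theta_0>t),\tag{3.1}$$
where the last inequality uses $\tau_0\le\theta_1$.

**Lemma 3.2.** *We have $T\asymp T_{\rm rel}\asymp T_*$ and $\mathbb P_\mu(\tau_0>tT)\le e^{-ct}$.*

*Proof.* By (3.1), $\mathbb P_\mu(\tau_0>t)\le e^{-t/T_{\rm rel}}$. Lemma 2.1(ii) with $L=\lceil x_0/q\rceil$ gives $T\ge cT_*$. It remains to show that $T_{\rm rel}\le CT_*$, for which we follow [14].

Cut $\mathbb Z$ into blocks of length $\lceil3/q\rceil$, and let $\mathcal G_i$ be the event that block $i-1$ contains an infection. For local $f$ let $f_i$ be its average over the blocks to the left of block $i$, and let $v_i=\mu(\mathrm{Var}_if_i)$, where $\mathrm{Var}_i$ is the variance over block $i$. Then $\mathrm{Var}f=\sum v_i$. Splitting $f$ according to $\mathcal G_i$, Cauchy–Schwarz gives
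$$v_i\le2\mu(\mathbf 1_{\mathcal G_i}\mathrm{Var}_if)+2e^{-3}(v_{i-1}+v_i).$$
Summing, and conditioning on the leftmost infection of block $i-1$, we get $T_{\rm rel}\le6T_{\rm rel}(7/q)$.

Excursions of $[1,L-1]$ which hit $L$ occur at mean intervals $p^{1-L}/\kappa(L)$, so $T_{\rm hit}(L)\le p^{-L}/\kappa(L)$. We conclude by (1.1) and Proposition 3.1. ∎

From now on we fix a sequence $q\to0$ with $\varphi(q)\to\varphi$ and write $G=G^\varphi$. By Helly's theorem we may pass to a subsequence along which $T\kappa(\lceil x/q\rceil)$ converges to a non-increasing function $\hat\kappa(x)$. We ignore the countably many exceptional values of $x$ caused by its discontinuities. The ratio
$$g=\hat\kappa/G$$
is bounded on bounded intervals and bounded away from $0$ on $(0,x_0]$.

### 3.2 Properties of $G$

For large $r\in\varphi+\mathbb Z$ we have $G=G_r$ exactly on $[x_{r+1},x_r]$, where $x_r=2^{1-r}\log(2^{r+1}/\pi)$. On this interval $2^r\asymp\log(1/x)/x$. Moreover $G_{r-1}(2x)=\pi2^{-r-1}G_r(x)$. Hence, for small $x$ and $1\le\rho\le4$,
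$$x^{C(\rho-1)}\le\frac{G(\rho x)}{G(x)}\le x^{c(\rho-1)},\qquad G(2x)=x^{1+o(1)}G(x).\tag{3.2}$$
For small $t$ we define $\ell_t$ by $tG(\ell_t)=1$. This is the distance over which an infection acts in time $t$. We also let
$$\mathcal K_K=\bigcup_r\{x:|x-x_r|\le K2^{-r}\}$$
be a neighbourhood of the corners of $G$.

Since $\int du/\cosh u=\pi$, we have $\int_{\mathbb R}H(G_{r+1}(z),G_{r+1}(x-z))\,dz=G_r(x)$. It follows that for all $\varepsilon\in(0,1/2)$ and $K>0$, and all $x$ small enough,
$$\int_{|z-x/2|\le\varepsilon x}H\big(G(z),G(x-z)\big)\,dz\ge\big(1-x^{c_\varepsilon}+c_K\mathbf 1_{\mathcal K_K}(x)\big)G(x),\tag{3.3}$$
with $c_\varepsilon,c_K>0$. Indeed, if $G(x)=G_r(x)$, we bound $G$ from below by $G_{r+1}$. If $x\in\mathcal K_K$, we also use that $G\ge2G_{r+1}$ on an interval of length $2^{-r}$ at distance $O((K+1)2^{-r})$ from $x/2$.

### 3.3 Sharp asymptotics

**Proposition 3.3.** *There exists $c_*\in(0,\infty)$ such that*
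$$\lim_{K\to\infty}\ \limsup_{x\to0,\ x\notin\mathcal K_K}|g(x)-c_*|=0.$$

The idea is that both $g$ and $1/g$ are almost submartingales along the same random walk.

*Proof.* By (3.2), both $xG(0.55x)$ and $x^2G(0.45x)$ are at most $x^cG(x)$ for small $x$. We pass to the limit in Proposition 2.3 with $b=\lfloor0.45L\rfloor$, in (2.3) and in Proposition 2.4. This gives
$$\hat\kappa(x)=(1+O(x^c))\int_{0.45x}^{0.55x}H\big(\hat\kappa(z),\hat\kappa(x-z)\big)\,dz.\tag{3.4}$$

Let $I_r=2^r[x_{r+1},x_r]$. Its endpoints are affine in $r$, with slopes $\log2$ and $2\log2$. Let $D_r(\xi)$ be the distance from $\xi$ to the complement of $I_r$. Set $g_r(\xi)=g(2^{-r}\xi)$ on $I_r$ and $g_r=1$ elsewhere.

In (3.4) substitute $x=2^{-r}\xi$ and $z=2^{-r-1}(\xi+u)$. By (3.2), the contribution of $|u|>D_r(\xi)/10$ is exponentially small in $D_r(\xi)$. Thus, with $w(u)=e^u/(2\cosh u)$,
$$g_r(\xi)=\int_{\mathbb R}\Big(\frac{w(u)}{g_{r+1}(\xi+u)}+\frac{w(-u)}{g_{r+1}(\xi-u)}\Big)^{-1}\frac{du}{\pi\cosh u}+O\big(e^{-cD_r(\xi)}\big).$$
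Let $U$ have density $e^u/(\pi\cosh^2u)$. It has mean $1$ and exponential tails. The inequality between harmonic and arithmetic means gives, for both signs,
$$g_r(\xi)^{\pm1}\le\mathbb E\big[g_{r+1}(\xi+U)^{\pm1}\big]+Ce^{-cD_r(\xi)}.\tag{3.5}$$

Let $S_n$ be the random walk with steps distributed as $U$. Since $\log2<0.7$ and $2\log2>1.3$,
$$D_{r+n}(\xi+S_n)\ge D_r(\xi)+0.3n-|S_n-n|.$$
So the errors in (3.5) along the walk have total expectation at most $Ce^{-c'D_r(\xi)}$. By submartingale convergence, $g_{r+n}(\xi+S_n)$ converges almost surely. By the Hewitt–Savage law, the limit is a constant $c_*$. It does not depend on $(r,\xi)$, because by the local central limit theorem the laws of $\xi+S_{n+i}$ and $\xi'+S_n$ merge in total variation for each fixed $i$. Iterating (3.5) now gives $g_r(\xi)^{\pm1}\le c_*^{\pm1}+Ce^{-c'D_r(\xi)}$, as desired. ∎

## 4 Proof of Theorem 1.1: lower bound

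Fix $R$. We realise all the East processes on $L^2(\Pi)$ as follows. Let $q'=-\log p$, and declare site $i\le R/q'$ infected if $X$ meets the cell $((i-1)q',iq']$. Let $\pi_q$ be the conditional expectation given the resulting configuration, so that $\pi_qf\to f$ for all $f$.

On the range of $\pi_q$, let $P^q_t$ be the semigroup of the half-line process speeded up by $T$, and let $\mathcal E_q$ be its Dirichlet form. Elsewhere set $\mathcal E_q=\infty$. In this section we prove the following.

**Proposition 4.1.** *Suppose that $f_q\to f$ weakly and $E=\liminf\mathcal E_q(f_q)<\infty$. Then $f\in\mathrm{Dom}$, $\nu_f(\mathcal K_K)<\infty$ for all $K$, and*
$$c_*\limsup_{\ell\to0}\frac{\nu_f([\ell,R])}{\log_2(1/\ell)}\le E.$$

A *marked configuration* is a pair $(X,y)$ with $y\in X$, and $a$ always denotes the gap of $y$. For a non-negative function $w$ of marked configurations we write
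$$\langle w\rangle=\Pi\Big(\sum_{y\in X}w(X,y)\,G(a)\,(\nabla_yf)^2\Big),$$
and we identify sets with their indicators. At most $R/\ell$ points have gap at least $\ell$. Together with the Mecke formula [13, Theorem 4.1], this gives
$$\nu_f([\ell,R])\le C_\ell\|f\|^2.\tag{4.1}$$

Fix $\varepsilon\in(0,1/100)$. Constants may now depend on $\varepsilon$ and $R$, except those implicit in $O(\varepsilon)$. We call $(X,y)$ *regular* if $|X|\le\log^2(1/a)$ and all gaps of $X$ are at least $(1-5\varepsilon)a$.

### 4.1 Regular configurations

**Lemma 4.2.** *We have $\limsup_{\ell\to0}\big\langle g(a)\mathbf 1_{\rm regular}\mathbf 1_{\{\ell\le a\le(2-20\varepsilon)\ell\}}\big\rangle\le E$.*

*Proof.* Choose $t$ so that $\ell_t=(1-6\varepsilon)\ell$. By the spectral theorem and reversibility,
$$\mathcal E_q(f_q)\ge\frac1t\mu\big(f_q(1-P_t^q)f_q\big)\ge\frac1t\sum_S\mu(S)\sum_{y\in S}P^q_t(S,S\setminus\{y\})\big(f_q(S)-f_q(S\setminus\{y\})\big)^2.\tag{4.2}$$
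The transition from $S$ to $S\setminus\{y\}$ occurs if $y$ is the only point of $S$ to be hit and every site which is hit ends up healthy.

Consider a regular $(X,y)$ with $a$ in the given range. Let $n=|X|$ and $\delta=1/\log(1/\ell)$. Reveal the history from left to right, using Lemma 2.1(iii) at $y$ and Lemma 2.1(i) at all other sites. The $\liminf$ as $q\to0$ of the corresponding transition probability is at least
$$\big(1-nt\hat\kappa((1+\varepsilon)\ell_t)\big)\big(1-e^{-(1-\delta)t\hat\kappa(a)}-a/\delta\big)-(n+1)\int_0^R\min(1,t\hat\kappa(x))\,dx.\tag{4.3}$$
By (3.2), the integral is $O(\ell)$ and $t\hat\kappa((1+\varepsilon)\ell_t)\le\ell^c$. Since $(1+\varepsilon)\ell_t\le a\le(2-\varepsilon)\ell_t$, we also have $\ell^{1-c}\le t\hat\kappa(a)\le\ell^c$. As $n\le\log^2(1/\ell)$, (4.3) equals $(1-o(1))t\hat\kappa(a)$, uniformly as $\ell\to0$.

By (4.1), $\nabla_yf_q\to\nabla_yf$ weakly in $L^2$ on marked configurations with $a\ge\ell$. The lemma follows from (4.2) by weak lower semicontinuity. ∎

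Let $\Lambda=\Lambda(\ell')$ be the set of regular marked configurations with $(1/2-\varepsilon)\ell'\le a\le\ell'$. Lemma 4.2 implies
$$\limsup_{\ell'\to0}\langle\Lambda\rangle\le CE,\qquad\liminf_{\ell'\to0}\langle g(a)\mathbf 1_\Lambda\rangle\le(1+O(\varepsilon))E.\tag{4.4}$$
The second bound is obtained by averaging over $\log_2\ell'$. Indeed, the intervals in Lemma 4.2 and in the definition of $\Lambda$ both have length $1+O(\varepsilon)$ on this logarithmic scale.

### 4.2 Transferring energy to finer scales

We now remove the regularity assumption. Deleting a point can be achieved by way of a point near the middle of its gap, and repeating this makes any configuration regular.

Let $x=y-a$. The *children* of $(X,y)$ are $(X\cup\{z\},z)$ and $(X\cup\{z\},y)$, for all $z$ with $|z-(x+y)/2|\le\varepsilon a$. A marked configuration has at most two parents. They are obtained by merging the marked gap with the gap to its right or to its left. We call it *ambiguous* if it has two parents, and we denote by $\mathcal B$ the set of ambiguous configurations.

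**Observation 4.3.** *No descendant of an ambiguous configuration is ambiguous.*

*Proof.* In an ambiguous configuration both gaps adjacent to the marked one lie in $[0.9a,1.1a]$. Suppose that both adjacent gaps of some configuration are at least $0.9a$. Then its children have the same property. Moreover, in each child one of the adjacent gaps exceeds $1.7$ times the marked one. ∎

*Proof of Proposition 4.1.* Fix a small $\ell$, then a positive integer $n$, then a much smaller $\ell'$. Let $\mathcal C$ be the set of marked configurations such that
$$\ell'<a\le\ell,\qquad|X|\le n+2\log_2(1/a),\qquad\text{all gaps are at least }\min(1/n,(1-5\varepsilon)a).$$
Let $(X,y)\in\mathcal C$, let $z$ be as above, and write $X'=X\cup\{z\}$ and $X''=X'\setminus\{y\}$. If $\ell'$ is small enough, then $(X',z)$, $(X',y)$ and $(X'',z)$ all belong to $\mathcal C\cup\Lambda$. We have
$$\nabla_yf(X)=-\nabla_zf(X')+\nabla_yf(X')+\nabla_zf(X'').$$
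Therefore, by Cauchy–Schwarz,
$$\begin{aligned}H\big(G(z-x),G(y-z)\big)(\nabla_yf(X))^2\le{}&(1+\sqrt a)\Big(G(z-x)(\nabla_zf(X'))^2+G(y-z)(\nabla_yf(X'))^2\Big)\\&+\frac2{\sqrt a}\,G(z-x)(\nabla_zf(X''))^2.\end{aligned}$$

We integrate over $z$ and over $(X,y)$ in a measurable set $\mathcal A\subset\mathcal C$. On the left we use (3.3) and on the right the Mecke formula. In the last term $y$ is no longer a point of the configuration, and integrating over it gives a factor $O(a)$. Writing $\mathsf p_{\mathcal A}$ for the number of parents in $\mathcal A$, we obtain
$$\langle\mathcal A\rangle+c_K\langle\mathcal A\cap\{a\in\mathcal K_K\}\rangle\le\langle\mathsf p_{\mathcal A}\rangle+C\mathcal R,\qquad\mathcal R=\langle a^c\mathbf 1_{\mathcal C\cup\Lambda}\rangle.\tag{4.5}$$
All these quantities are finite by (4.1).

Suppose that no element of $\mathcal S\subset\mathcal C$ descends from another, and let $\mathcal D$ be the set of descendants of $\mathcal S$ in $\mathcal C\cup\Lambda$. Apply (4.5) to $\mathcal A=\mathcal S\cup(\mathcal D\cap\mathcal C)$. Since $\mathsf p_{\mathcal A}\le\mathbf 1_{\mathcal D}+\mathbf 1_{\mathcal D\cap\mathcal B}$, the term $\langle\mathcal D\cap\mathcal C\rangle$ cancels and
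$$\langle\mathcal S\rangle\le\langle\Lambda\rangle+\langle\mathcal D\cap\mathcal B\rangle+C\mathcal R.\tag{4.6}$$
We draw three conclusions.

- By Observation 4.3 we may take $\mathcal S=\mathcal B\cap\mathcal C$, and then $\mathcal D\cap\mathcal B=\varnothing$. Thus $\langle\mathcal B\cap\mathcal C\rangle\le\langle\Lambda\rangle+C\mathcal R$.
- We may take $\mathcal S=\mathcal C\cap\{a\in J\}$ for any interval $J=((1/2+\varepsilon)v,v]$. Thus $\langle\mathcal C\cap\{a\in J\}\rangle\le3\langle\Lambda\rangle+C\mathcal R$.
- Taking $\mathcal A=\mathcal C$ in (4.5) gives $c_K\langle\mathcal C\cap\{a\in\mathcal K_K\}\rangle\le3\langle\Lambda\rangle+C\mathcal R$.

Summing the second bound over a geometric sequence of intervals, with weights $v^c$, yields $\mathcal R\le C\ell^c(\langle\Lambda\rangle+\mathcal R)$. So $\mathcal R\le C\ell^c\langle\Lambda\rangle$ for $\ell$ small enough, uniformly in $n$ and $\ell'$.

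Now let $\ell'\to0$, using (4.4), and then $n\to\infty$. The three bounds show that $\langle\mathcal B\rangle<\infty$, that $f\in\mathrm{Dom}$ and that $\nu_f(\mathcal K_K)<\infty$.

In particular, the contribution of $\mathcal K_K$ to $\langle\Lambda\rangle$ vanishes as $\ell'\to0$. By Proposition 3.3 and (4.4), $\liminf\langle\Lambda\rangle\le(1+O(\varepsilon))E/c_*$. Returning to (4.6), we get
$$\nu_f\big(((1/2+\varepsilon)\ell,\ell]\big)\le(1+O(\varepsilon))E/c_*+\langle\mathcal B\cap\{a\le\ell\}\rangle+C\ell^cE.$$
The last two terms vanish as $\ell\to0$. We conclude by summing over scales and letting $\varepsilon\to0$. ∎

## 5 Proof of Theorem 1.1: upper bound

The key ingredient is the following exact inequality.

**Lemma 5.1.** *Let $P_t$ be the semigroup of the East process on $[1,L]$, and let $\chi_y(S)=\mathbb P_S(\theta_y\le t)$. For all $f$,*
$$\mu\big(f(1-P_t)f\big)\le\sum_{y=1}^L\mu(\chi_y\mathrm{Var}_yf).$$

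*Proof.* We proceed by induction on $L$. Write $f=f_0+f_1\cdot(n_L-q)/\sqrt{pq}$, where $f_0$ and $f_1$ only depend on $[1,L-1]$. Denoting by $S_t$ the stationary process,
$$\mu(fP_tf)=\mu(f_0P_tf_0)+\mu(f_1P_tf_1)-\mathbb E\big[f_1(S_0)f_1(S_t)\mathbf 1_{\{\theta_L\le t\}}\big].$$
By Cauchy–Schwarz and time reversal, the last expectation is at most $\mu(\chi_Lf_1^2)=\mu(\chi_L\mathrm{Var}_Lf)$. We conclude by applying the induction hypothesis to $f_0$ and $f_1$. Indeed, $\mu(f^2)=\mu(f_0^2)+\mu(f_1^2)$, and the same decomposition holds for $\mu(\chi_y\mathrm{Var}_yf)$ when $y<L$. ∎

**Proposition 5.2.** *The set $\mathrm{Dom}$ is dense. For every $f\in\mathrm{Dom}$ there exist $f_q\to f$ in $L^2(\Pi)$ such that*
$$\limsup\mathcal E_q(f_q)\le c_*\liminf_{\ell\to0}\frac{\nu_f([\ell,R])}{\log_2(1/\ell)}.$$

*Proof.* First suppose only that $\int d\nu_f/G<\infty$, and apply Lemma 5.1 to $\pi_qf$. If the nearest infection to the left of $y$ is at distance $L$, then $\chi_y\le h_{tT}(L)$. By the Poincaré inequality for Poisson processes [13, Theorem 18.7], the variance of $f$ over a cell is at most the mean of $\int_{\rm cell}(f(X\cup\{z\})-f(X))^2dz$.

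Set $\hat h_t(a)=\limsup_qh_{tT}(\lceil a/q'\rceil-1)$, with the convention $h_{tT}(0)=1$. Convexity of the variance, the Mecke formula and Fatou's lemma give
$$\limsup_{q\to0}\mu\big(\pi_qf\,(1-P^q_t)\pi_qf\big)\le\int\frac{\hat h_t}{G}\,d\nu_f.\tag{5.1}$$
Let $f_{q,t}=P^q_{t/2}\pi_qf$. By the spectral theorem, both $t\mathcal E_q(f_{q,t})$ and $\|f_{q,t}-\pi_qf\|^2$ are at most the quadratic form on the l.h.s. of (5.1). Since $\hat h_t\le\min(1,t\hat\kappa)$, the r.h.s. vanishes as $t\to0$. So the weak limit points of $f_{q,t}$ as $q\to0$, which lie in $\mathrm{Dom}$ by Proposition 4.1, approximate $f$. This applies to any $f$ in the range of some $\pi_q$, so $\mathrm{Dom}$ is dense.

Now let $f\in\mathrm{Dom}$, so that $\int a^c\,\nu_f(da)<\infty$ for every $c>0$. Let $J_t=[(1-\varepsilon)\ell_t,(2+\varepsilon)\ell_t]$. We always have $\hat h_t/(tG)\le g$, and we claim that
$$\frac{\hat h_t(a)}{tG(a)}\le Ca^c\qquad\text{for }a\notin J_t.\tag{5.2}$$
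Only small $a$ need to be considered. If $a<(1-\varepsilon)\ell_t$, the ratio is at most $G(\ell_t)/G(a)\le a^c$ by (3.2). If $a>(2+\varepsilon)\ell_t$, take $b=(1/2-\varepsilon')a$ with $\varepsilon'\ll\varepsilon$. By (3.2), with absolute constants $c$ and $C$,
$$tG(b)\le a^{c\varepsilon},\qquad aG(b)\le a^{-C\varepsilon'}G(a),\qquad aG(a-b)\le a^{c\varepsilon'}G(a).$$
Lemma 2.2 then proves (5.2).

By (2.1), $\hat h_t(a)=O(t^2)$ for fixed $a$. Dominated convergence therefore gives, as $t\to0$,
$$\limsup_{q\to0}\mathcal E_q(f_{q,t})\le\int_{J_t}g\,d\nu_f+o(1).\tag{5.3}$$
The r.h.s. is bounded. Letting $t\to0$ slowly with $q$, Proposition 4.1 applies to $f$ and shows that $\nu_f(\mathcal K_K)<\infty$. By Proposition 3.3 we may thus replace $g$ by $c_*$ in (5.3). Averaging over $\log_2\ell_t$ gives
$$\liminf_{t\to0}\nu_f(J_t)\le(1+O(\varepsilon))\liminf_{\ell\to0}\frac{\nu_f([\ell,R])}{\log_2(1/\ell)}.$$
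A diagonal argument in $t$ and $\varepsilon$ completes the proof. ∎

## 6 Proof of Theorem 1.1: conclusion

**The half-line.** Every $\varphi$ is the limit of $\varphi(q)$ along some sequence $q\to0$. Propositions 4.1 and 5.2 show that the limit (1.2) exists, and that $\mathcal E_q\to c_*\mathcal E^\varphi$ in the sense of Mosco along our subsequence. A Mosco limit is closed, and Mosco convergence is equivalent to strong convergence of the resolvents [15, Section 2]. Hence $P^q_t\pi_q$ converges strongly to the semigroup of $c_*\mathcal E^\varphi$. This semigroup is therefore Markovian, and $\mathcal E^\varphi$ is a Dirichlet form.

By the Markov property, $X^q\to X^\varphi(c_*\,\cdot)$ on $(0,R]$. Consistency in $R$ is inherited from the East process.

**The line.** Fix $t$. Call a site *persistent* if it is initially infected and is not hit by time $tT$. Let $\xi$ be the first non-negative persistent site of the process on $\mathbb Z$.

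Consider a block of $2L$ sites with $L=\lceil1/q\rceil$, and condition on the history to its left. By Lemma 2.1(ii), with probability at least $c_t>0$ its $L$-th site is not hit and one of its last $L+1$ sites is initially infected. The first such site is persistent. Hence $\mathbb E_\mu[\xi]\le C_t/q$.

Up to time $tT$, the process to the right of $\xi$ is a stationary half-line process. Let $Z_x$ be the translates of a bounded function $Z_0$ of the process on $\{1,2,\dots\}\times[0,tT]$. Comparing $\sum_{x<n}Z_x$ with $\sum_{x<n}Z_{\xi+x}$, we get
$$\Big|\mathbb E_\mu[Z_0]-\frac1n\sum_{x=0}^{n-1}\mathbb E^+_\mu[Z_x]\Big|\le\frac{2C_t\|Z_0\|_\infty}{qn},$$
where $\mathbb E^+_\mu$ refers to the half-line. Take $n=\lfloor R/q\rfloor$, let $q\to0$ and then $R\to\infty$. This proves both the existence of $\bar X^\varphi$ and the convergence $\bar X^q\to\bar X^\varphi(c_*\,\cdot)$.

**The infection time.** The numbers of points in $(0,1]$ have bounded moments, so their covariances converge. By (3.1), $\mathbb P_\mu(\tau_0>tT)\to\Theta^\varphi(c_*t)$. The l.h.s. has integral $1$ and is dominated by Lemma 3.2, so $c_*=c_\varphi$. In particular the limit does not depend on the subsequence. This proves (a) and (b).

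**Dependence on the phase.** Decomposing according to the nearest initial infection to the left of the origin,
$$\mathbb P_\mu(\theta_0>tT)\sum_{L\ge1}qp^{L-1}\,\mathbb P_\varnothing(\theta_L\le tT)\le\mathbb P_\mu(\theta_0\le tT)\le\sum_{L\ge1}qp^{L-1}h_{tT}(L).$$
Let $q\to0$ and then $t\to0$. By Lemma 2.1(i), Lemma 2.1(iii) with $\delta=1/2$, and (3.2), both sides are $(1+o(1))\ell_t$. Since (3.2) also gives $\ell_{ct}\sim\ell_t$, we obtain for every fixed $c>0$
$$1-\Theta^\varphi(ct)\sim\ell_t=\max_{r\in\varphi+\mathbb Z,\ r\ge0}2^{-r}\log(\alpha_rt).$$
For $t=1/\alpha_\rho$ and bounded $r-\rho$ we have $\log(\alpha_rt)\sim(r-\rho)\rho\log2$, which gives (1.3). The maximum in (1.3) is largest only when $\varphi-\rho\equiv1/\log2$. So $\varphi$ can be read off from any linear time change of $\Theta^\varphi$, and hence of $\bar X^\varphi$ or $X^\varphi$. This proves (c). ∎

Corollary 1.2 follows by compactness of $\mathbb R/\mathbb Z$. For its last assertion, note that all the limit laws of $\tau_0/T$ are carried by $(0,\infty)$, so any admissible time scale is of order $T$.

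**Remark 6.1.** By (2.1) and Lemma 2.1(i), the probability that $X^\varphi$ has no point in $(0,x]$ at time $0$, and has one in $(x/2,x]$ at time $t$, is $O(t^n)$ for every $n$. If waves longer than $x$ occurred at a positive rate, it would be at least of order $t$.

## Appendix A Proof of Proposition 3.1

### A.1 Approximate solutions

Let $B=2^{k_0}$ be the power of $2$ in $[N,2N)$ and let $\beta=\pi^2/8$. For real $s\ge0$ set
$$B_s=2^sB,\qquad A_s=\Big(\frac q2\Big)^{k_0}\frac{(\pi qB/2)^s\,2^{s(s-1)/2}}{\Gamma(s+\beta)},\qquad F_s(y)=A_s\Big(1-\frac y{B_s}\Big)^s\mathbf 1_{\{y<B_s\}}.$$
Then
$$\frac{A_{s+1}}{A_s}=\frac{\pi qB_s}{2(s+\beta)},\qquad F_{s+1}(2y)=\frac{\pi q}2\,\frac{B_s-y}{s+\beta}\,F_s(y).\tag{A.1}$$
Substituting $\xi=(1+u/n)/2$ and using $\int u^2du/\cosh u=\pi^3/4$, we find
$$\int_0^1H\big(\xi^n,(1-\xi)^n\big)\,d\xi=\frac{2^{-n}}{2n}\Big(\int_{\mathbb R}\frac{1-u^2/(2n)}{2\cosh u}\,du+O(n^{-2})\Big)=\frac{\pi2^{-n}}{4(n+\beta)}\big(1+O(n^{-2})\big).$$
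Hence, for all integers $n\ge0$, with the convention $H(0,0)=0$,
$$q\int_{\mathbb R}H\big(F_n(z),F_n(y-z)\big)\,dz=e^{O((n+1)^{-2})}F_{n+1}(y).\tag{A.2}$$

We set $T_*=1/A_N\asymp\alpha_N\Gamma(N+1)N^\beta$. To an integer $n$ we associate $r=N+\log_2(N/B)-n\in\varphi(q)+\mathbb Z$, so that $qB_n=N2^{-r}$. By (A.1), for bounded $r$ we have $A_n/A_{n+1}\sim2^{r+1}/\pi=\alpha_r/\alpha_{r-1}$. Moreover $A_n\asymp A_N$ when $r\in[0,1)$. Therefore, for fixed $x$, bounded $r\ge0$ and $q$ small enough,
$$T_*F_n(x/q+O(1))\asymp G_r(x),\tag{A.3}$$
with absolute implicit constants.

### A.2 Lower bound

Let $\underline F(L)=\max F_n(L-1)$, the maximum being over integers $0\le n\le N-10$. In view of (A.3), both lower bounds of Proposition 3.1 follow from the next lemma.

**Lemma A.1.** *For all $L\le1/q$ we have $\underline\kappa(L)\ge c\underline F(L)$.*

*Proof.* By (A.1), for $1\le n\le N-10$ and $q$ small,
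$$A_{n-1}/A_n\ge n/(qB_n)>e^4.\tag{A.4}$$
For $L\le B$ we keep only the term $a=\lfloor L/2\rfloor$ in Proposition 2.4 and iterate. This gives $\underline\kappa(L)\ge c(q/2)^{k_0}\ge c'\underline F(L)$.

Let $L>B$ and let $n$ attain the maximum in $\underline F(L)$, so that $n\ge\max(1,\log_2(L/B))$. Set $v=nL/B_n$. If $B_{n-1}\le2L$, then $v\ge n/4$. Otherwise
$$A_n\ge F_n(L-1)\ge F_{n-1}(L-1)\ge A_{n-1}e^{-4v},$$
and (A.4) gives $v\ge1$ and $e^{4v}\ge v/(qL)\ge1/(qL)$.

Since $F_{n-1}$ is non-increasing,
$$\sum_{L/3\le a\le0.55L}H\big(\underline F(a),\underline F(L-a)\big)\ge\int_{|z-(L-1)/2|\le L/25}H\big(F_{n-1}(z),F_{n-1}(L-1-z)\big)\,dz.$$
As $\frac12\min\le H\le\min$, this range carries a fraction at least $\max(1-2e^{-v/13},(1-e^{-v/13})/2)$ of the integral over $\mathbb R$. Proposition 2.4 and (A.2) thus give
$$\frac{\underline\kappa(L)}{\underline F(L)}\ge e^{-C(n^{-2}+(qL)^c)}\min_{a\le2L/3}\frac{\underline\kappa(a)}{\underline F(a)}.$$
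When this is iterated down to scale $B$, the exponents have a bounded sum. ∎

### A.3 Upper bound

The function $\max_nF_n$ fails to be a supersolution at its corners, so we smooth them. Let $\gamma>0$ be a small absolute constant and set
$$F(y)=\Big(\int_0^NF_s(y)^\gamma\,\omega(s)\,ds\Big)^{1/\gamma},\qquad\omega(s)=\frac N{(1+N\,\mathrm{dist}(s,\mathbb Z))^2}.$$
The weight $\omega$ has mass between $1$ and $2$ per period, and $\omega(s)\le(1+N|s-s'|)^2\omega(s')$.

Let $M_0$ be large depending on $\gamma$. We parametrise lengths by $y=y_j=B_j(1-j/N)$, for real $j\in[M_0,N-M_0]$, and we write
$$m=N-j,\qquad M=\min(j,m)\asymp\frac{jm}N,\qquad\lambda=\frac N{B_j}=\frac my=\frac j{B_j-y},\qquad d_s=\frac{B_s-y}{B_j-y}.$$
Note that $\partial_j\log y_j=\log2-1/m$ and $qy\asymp m2^{-m}$. In the next two lemmas the constants do not depend on $\gamma$.

**Lemma A.2.** *There is an absolute constant $D_0$ such that*
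$$\int_{d_s>0,\ d_s\notin[1/D_0,D_0]}(1+1/d_s)F_s(y)^\gamma\omega(s)\,ds\le e^{-\gamma M}F(y)^\gamma.$$
*Consequently $-F'(y)/F(y)\asymp\lambda$.*

*Proof.* Consider $s\le N$ with $d=d_s>0$. We have $2^{s-j}=(m+jd)/N$. Hence $|s-j|\le|\log_2d|$, $s\ge j/2$, $\log d\le Cm$ and
$$\frac{\partial s}{\partial\log d}=\frac{jd}{(m+jd)\log2}.$$
Let $w=sB_s/(B_s-y)\ge s$. Direct differentiation gives
$$\partial_s\log F_s(y)=(w-N)\log2+\log\frac Nw+O(1),\qquad w-N=s-j+m\Big(\frac s{jd}-1\Big),\tag{A.5}$$
and $|\log(N/w)|\le|w-N|/10$. There are four ranges.

- If $d\le1/4$, then $w-N\ge m/(8d)$.
- If $1/4\le d\le4$, then $|w-N|\le Cm$.
- If $d\ge4$ and $s-j\le m/4$, then $w-N\le-m/4$.
- If $s-j\ge m/4$, then $d\ge2^{m/4}$ and $w-N\le1$.

In the first three ranges the derivative of $\log F_s(y)$ w.r.t. $\log d$ is respectively at least $cM$, $O(M)$ and at most $-cM$. In the last one $\log F_s(y)$ increases by at most $Cm$, after having decreased by $cMm$ in the third. Therefore
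$$F_s(y)\le e^{CM-cM|\log d|}F_j(y)\quad\text{for all }s,\qquad F_s(y)\ge e^{-CM}F_j(y)\quad\text{if }1/4\le d\le4.$$

Let $\Omega(D)$ be the $\omega$-mass of $\{1/D\le d_s\le D\}$. We claim that $\Omega(D)\le CM^2D^3\Omega(4)$ for $D\ge4$. If $j\ge m$, the set for $D=4$ contains a whole period, and $\Omega(D)\le C\log D$. If $j<m$, the set for $D=4$ has length at least $cM/N$, while $|s-j|\le CMD/N$ on the larger set. In both cases the claim follows.

Summing over dyadic $D\ge D_0$, the ratio of the integral in the statement to $F(y)^\gamma$ is at most $\sum_DCM^2D^4e^{C\gamma M}D^{-c\gamma M}$. This is at most $e^{-\gamma M}$ for a large absolute $D_0$ and large $M_0$.

Finally, $-F'/F$ is the average of $\lambda_s=s/(B_s-y)=\lambda s/(jd_s)$ with weight $F_s(y)^\gamma\omega(s)$. We have $\lambda_s\asymp\lambda$ on the main range and $\lambda_s\le C\lambda(1+1/d_s)$ everywhere. ∎

**Lemma A.3.** *If $\gamma$ is small enough and $M_0+1\le j\le N-M_0-1$, then*
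$$q\int_{|v|\le y/5}H\big(F(y+v),F(y-v)\big)\,dv\le(1+CM^{-2})F(2y),\qquad qF(y)\le C\lambda F(2y).$$

*Proof.* Let $\mathsf E$ be the average over $\{s:1/(2D_0)\le d_s\le2D_0\}$ with weight $F_s(y)^\gamma\omega(s)$. On this set $|s-j|\le C$. Let
$$\bar\lambda=\mathsf E\lambda_s,\qquad W=\lambda_s/\bar\lambda\in[c,C],\qquad V=\mathsf E(W-1)^2,\qquad\eta=\gamma V+M^{-2}\le1/2.$$
By (A.1), periodicity of $\omega$, Lemma A.2 and Jensen's inequality,
$$F(2y)\ge\frac{\pi qF(y)}{2\bar\lambda}\Big(1-\frac\beta j-CM^{-2}\Big)e^{-\mathsf E\log W}\ge\frac{\pi qF(y)}{2\bar\lambda}\Big(1-\frac\beta j-CM^{-2}+cV\Big).\tag{A.6}$$
This proves the second assertion.

For the first one put $u=\bar\lambda v$ and $u_0=C_1\log(1/\eta)$. By Lemma A.2 the integrand is at most $F(y)e^{-c|u|}$. So, for a large absolute $C_1$, the range $|u|>u_0$ contributes at most $C\eta\,qF(y)/\bar\lambda$.

If $|u|\le u_0=O(\log M)$, then $|v|$ is negligible compared to $y$ and to $B_j-y$. Lemma A.2 applied at $y+v$ therefore gives
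$$F(y+v)\le(1+M^{-2})F(y)\big(\mathsf E(1-Wu/s)^{\gamma s}\big)^{1/\gamma}.$$
Using $W^2\ge2W-1$, we have
$$s\log(1-Wu/s)\le-u-\frac{u^2}{2j}-(W-1)\Big(u+\frac{u^2}j\Big)+C\frac{1+|u|^3}{j^2}.$$
Since $\mathsf EW=1$, Taylor's formula yields
$$\frac1\gamma\log\mathsf Ee^{-\gamma(W-1)(u+u^2/j)}\le C\gamma Vu^2e^{C\gamma|u|},$$
and for small $\gamma$ this is bounded on $|u|\le u_0$. Altogether,
$$F(y+v)\le F(y)e^{-u}\Big(1-\frac{u^2}{2j}+C\eta(1+u^4)e^{|u|/2}\Big).$$
The bracket is even in $u$, and $H(e^{-u},e^u)=1/(2\cosh u)$. So the l.h.s. of the first assertion is at most
$$\frac{\pi qF(y)}{2\bar\lambda}\Big(1-\frac\beta j+C\gamma V+CM^{-2}\Big).$$
We conclude by comparing with (A.6) and taking $\gamma\le c/C$. ∎

We now fix $\gamma$ and $M_0$, and allow constants to depend on them. It remains to start the induction.

**Lemma A.4.** *For $y_{M_0}\le L\le y_{M_0+4}$ we have $\kappa(L)\le CF(L)$.*

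*Proof.* Let $k\le2\log_2N$ and $0\le\Delta<2^{k-1}$. Set $L=2^k-\Delta$ and $\varsigma_k(\Delta)=(2/q)^k\kappa(L)$. We first show that
$$\varsigma_k(\Delta)\le e^{C\log^2(\Delta+2)}.\tag{A.7}$$
Proposition 2.3 with $b=\lfloor L/2\rfloor$ gives $\kappa(L)\le CqL\kappa(\lceil L/2\rceil)$, so that $\kappa(L)\le q^ke^{Ck^2}$. This proves (A.7) if $k\le2$ or $\Delta\ge2^{k-2}$.

Otherwise we take $b=L-2^{k-1}-1$. By the bound just obtained, the error terms and the terms with $a>2^{k-1}$ contribute at most $q^{k+1}e^{Ck^2}$. The remaining $\Delta+1$ terms are each at most $q\kappa(\lceil L/2\rceil)$, with an extra factor $1/2$ if $\Delta=0$. Thus
$$\varsigma_k(0)\le\varsigma_{k-1}(0)+\sqrt q,\qquad\varsigma_k(\Delta)\le2(\Delta+1)\varsigma_{k-1}(\lfloor\Delta/2\rfloor)+\sqrt q,$$
and (A.7) follows by iteration.

In the range of the lemma $L\asymp N$. The values of $s$ with $1\le B_s-L\le2$ form an interval of length of order $1/N$, whose $\omega$-mass is at least $c(\Delta+1)^{-2}$. On this interval
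$$F_s(L)\asymp(q/2)^{\log_2L}\ge(q/2)^ke^{c\Delta}.$$
Hence $F(L)\ge c(q/2)^ke^{c\Delta}(\Delta+1)^{-2/\gamma}$, and (A.7) concludes the proof. ∎

*Proof of the upper bound in Proposition 3.1.* Let $y_{M_0+4}<L\le y_{N-M_0}$ and $y=y_j=(L-1)/2$. Apply Proposition 2.3 with $b=\lfloor(1/2-\varepsilon_0)L\rfloor$, where $\varepsilon_0$ is a small absolute constant. The terms with $a\ge L-b$ are absorbed in the first error term. By monotonicity,
$$\sum_{b<a<L-b}H\big(F(a),F(L-a)\big)\le\int_{|v|\le y/5}H\big(F(y+v),F(y-v)\big)\,dv.$$
By Lemmas A.2 and A.3,
$$qLF(L-b)\le Cme^{-c\varepsilon_0m}F(2y),\qquad(qL)^2F(b)\le Cm^22^{-m}e^{C\varepsilon_0m}F(2y),$$
and $F(2y)\le(1+C2^{-j})F(L)$. Therefore
$$\frac{\kappa(L)}{F(L)}\le(1+CM^{-2})\max_{0.4L\le a\le0.6L}\frac{\kappa(a)}{F(a)}.$$
Each iteration decreases $j$ by at least $1/2$, so the product of these factors is bounded. With Lemma A.4 we obtain $\kappa\le CF$ on $[y_{M_0},y_{N-M_0}]$.

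Finally, let $x\le x_0=M_02^{-M_0-1}$ and $L=\lceil x/q\rceil=y_j$. Then $m$ stays bounded as $q\to0$. By Lemma A.2, only $|s-j|\le\log_2D_0$ matters in $F(L)$. By (A.5), on this range $F_s(L)\le e^{Cm|s-n|}F_n(L)$, where $n$ is the integer nearest to $s$. Since $\omega$ concentrates on the integers as $q\to0$, for small $q$ we get $F(L)\le C\max F_n(L)$, the maximum being over these integers $n$. The conclusion follows from (A.3). ∎
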